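\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sU}{{\mathcal U}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\red}{red}

\title[Real forms and the word problem]{A rational surface whose real forms\\ cannot be classified by any algorithm}
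\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finitely presented group, we construct a smooth complex projective rational surface with real forms indexed by words, two of which are isomorphic over $\R$ exactly when the words are equal in the group. Thus isomorphism between the real forms of a single surface can be undecidable. We also show that no algorithm decides whether a smooth complex rational surface has a real form. The proof determines all isomorphisms between our surfaces. In particular, their automorphism groups are free of infinite rank.
\end{abstract}

\maketitle

\section{Introduction}

A {\it real form} of a complex projective variety $V$ is a variety over $\R$ whose complexification is isomorphic to $V$. A smooth projective surface may have infinitely many real forms up to isomorphism over $\R$ \cite{DO19}. Our main result says that there may be no way to tell them apart, and that their existence cannot be tested.

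\begin{theorem}\label{thm:main}
Let $Q$ be a group given by a finite presentation. There are a smooth complex projective rational surface $X$, a finitely generated field $k\subset\R$, and an algorithm which attaches to each word $w$ in the generators of $Q$ smooth projective rational surfaces $X_w$ over $k$ and $V_w$ over $k(\sqrt{-1})$, such that
\begin{enumerate}
\item $\Aut(X)$ is discrete and is a free group of infinite rank;
\item every $X_w$ defines a real form of $X$, and $X_u$, $X_w$ are isomorphic over $\R$ if and only if $u=w$ in $Q$;
\item if $w=1$ in $Q$, then $V_w\simeq X$ over $\C$; if $w\ne1$ in $Q$, then $V_w$ is not isomorphic over $\C$ to its complex conjugate, and so it has no real form.
\end{enumerate}
\end{theorem}

Varieties are given to an algorithm by equations with coefficients in a fixed finitely generated field. A computably enumerable equivalence relation is {\it universal} if every computably enumerable equivalence relation is its pull-back by a computable map. Such a relation is undecidable.

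\begin{corollary}\label{cor:main}
Let $d\ge2$ be an integer.
\begin{enumerate}
\item Some smooth complex projective rational variety of dimension $d$ has a computable sequence of real forms on which isomorphism over $\R$ is a universal computably enumerable equivalence relation.
\item No algorithm decides whether a smooth complex projective rational variety of dimension $d$ has a real form, nor whether it has only finitely many.
\end{enumerate}
\end{corollary}

For instance, the isomorphism problem for finitely presented groups and the one for projective varieties of all dimensions over $\overline\Q$ both reduce to the comparison of real forms of one surface. Yet the $X_w$ are blow-ups of a fixed real surface at real points of a fixed rational curve, so they are all deformation equivalent over $\R$.

The first smooth projective variety with infinitely many real forms and a discrete, non-finitely generated automorphism group is a sixfold of Lesieutre \cite{Le18}. Dinh and Oguiso obtained surfaces by blowing up a K3 surface \cite{DO19}. Rational surfaces with infinitely many real forms were found by Dinh, Oguiso and Yu \cite{DOY23}, and rational surfaces with a discrete, non-finitely generated automorphism group by Dinh, Oguiso, Yu and Zhou \cite{DOYZ26}. On the algorithmic side, Totaro asked whether isomorphism of varieties is decidable; see \cite{Po14,Ya21} for this question and for decidable cases, and \cite{Po11} for an undecidable problem about automorphisms. Note that in Theorem \ref{thm:main}(2) all the varieties are already known to be isomorphic over $\C$.

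As in \cite{DO19}, we blow up fixed points of a group of automorphisms and then tangent directions at these points. We arrange that the action on the directions resembles that of a Mihailova subgroup of a product of two free groups \cite{Mi58}. This requires arbitrarily many parameters, which K3 surfaces do not have. We use instead Cremona transformations fixing a smooth cubic pointwise, a classical source of automorphisms studied by Blanc \cite{Bl08}. Our transformations are not themselves automorphisms. They are the edges of a cube of surfaces, and the loops of this cube give exactly the automorphisms which fix the cubic pointwise.

The main difficulty is that a blow-up of a rational surface may acquire new isomorphisms. To exclude them, we let all centres degenerate onto the cubic and blow up one more transcendental point of it. A limit of rational curves cannot contain a smooth cubic, an observation that we borrow from de Fernex \cite{dF05}. We deduce that every isomorphism respects the restriction of line bundles to the limit cubic, and this restriction singles out the last exceptional curve. Blowing up a very general point of a pointwise fixed curve was suggested in \cite[Remark 3]{Le18} and exploited, by a different method, in \cite{DOYZ26}.

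In Section \ref{sect2}, we attach surfaces to a special system of Cremona transformations and describe their isomorphisms, see Theorem \ref{thm:isom}. The rigidity statement needed there is proved in Section \ref{sect3}. In Section \ref{sect4}, we construct special systems with prescribed differentials. In Section \ref{sect4b}, we choose these differentials according to $Q$ and prove the results above.

Transcendental parameters are essential to our proof, and our surfaces are far from minimal. So we leave the following problems open. The second one is \cite[Problem 1.3]{DO19}.

\begin{problem}
Does Theorem \ref{thm:main} hold with $k$ a number field?
\end{problem}

\begin{problem}
Does every smooth complex projective variety with nef canonical class have only finitely many real forms?
\end{problem}

\section{General strategy of construction from a special system}\label{sect2}

Until the last step of the paper, we work over the algebraically closed field $\Omega$ of complex Puiseux series in $t$. Set
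$$K_\R:=\R((t))\subset K:=\C((t))\subset\Omega .$$
Complex conjugation acts on the coefficients and is denoted by a bar. An object is called {\it real} if it is defined over $K_\R$. Every point of $\P^2(\Omega)$ has a {\it reduction} in $\P^2(\C)$, its limit at $t=0$.

Fix a smooth cubic $C\subset\P^2$ defined over $\Q$, without complex multiplication, and let $h$ be the class of $\sO(1)|_C$. Strict transforms of $C$ are also denoted by $C$. For a finite set $B\subset C$, let $Y_B$ be the blow-up of $\P^2$ at $B$. We write $H$ for the pull-back of a line and $E_x$ for the total transform of the exceptional curve of a centre $x$.

Fix distinct points $c_1,c_2\in C(\R)$. Choose real points $P_1,P_2\in\P^2$ with reductions $c_1,c_2$, such that the four affine coordinates of $(P_1,P_2)$ are algebraically independent over $\Q$. In particular $P_j\notin C$. Let $T_j$ be the tangent plane at $P_j$, and let $\sD_j\subset\P(T_j)(K)$ be the open set of directions which reduce to the tangent direction of $C$ at $c_j$.

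Let $q\subset C$ consist of four points, no three on a line. The conics through $q$ define a conic bundle $z:Y_q\to\P^1$ with three singular fibres and with fibre class $L:=2H-\sum_{x\in q}E_x$. The class $e:=L|_C$ has degree $2$. Let $x\mapsto x'$ be the involution of $C$ given by $x+x'\in|e|$.

\begin{lemma}\label{lem:block}
Let $s\in H^0(C,6e)$ have as zeros a set $S$ of twelve points, lying on twelve distinct smooth fibres transverse to $C$. Assume that $S\cup S'$ is disjoint from $q$. Then $s$ defines a Cremona transformation $g=g(q,s)$ which induces an isomorphism $Y_{q\cup S}\to Y_{q\cup S'}$ equal to the identity on $C$, and
$$g^*H=H+2v,\qquad v:=6L-\sum_{x\in S}E_x .$$
The same formula holds for $g^{-1}$ with $S'$ in place of $S$.
\end{lemma}

\begin{proof}
The anticanonical curve $C$ meets each component of a singular fibre once. Contracting one component in each of them, we get a bundle $\P(V)\to\P^1$ of rank one quotients, in which $C$ is embedded as a bisection. As $\sO(1)(-C)$ has degree $-1$ on the fibres, $V=z_*(\sO(1)|_C)$. Multiplication by $s$ is therefore a map $V\to V(6)$, and we let $g$ be the induced birational self-map of $\P(V)$.

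On a fibre meeting $C$ at two distinct points $x,x'$, the map $g$ is diagonal with fixed points $x,x'$ and eigenvalues $s(x),s(x')$. So $g$ is the identity on $C$ and does not depend on the chosen contraction. It is an isomorphism near every fibre which contains no zero of $s$. Near the fibre through $x\in S$, it is the elementary transformation which blows up $x$ and contracts the fibre to $x'$. The three centres of $Y_q\to\P(V)$ lie on $C$, so $g$ lifts to the required isomorphism, and it preserves the components of the three singular fibres of $z$.

The class $g^*H-H$ is orthogonal to these components, hence is a combination of $L$ and the $E_x$ with $x\in S$. The equations $g^*H\cdot(L-E_x)=0$ and $(g^*H)^2=1$ give its coefficients. Finally, $g^{-1}$ is defined by the image of $s$ under the involution.
\end{proof}

\begin{definition}\label{def:special}
A {\it special system} consists of a set $B_0\subset C(\R)$ of $33$ points, a finite set $I$ with an involution $i\mapsto\bar\imath$, and pairs $(q_i,s_i)$, $i\in I$, defined over $K$, such that $(q_{\bar\imath},s_{\bar\imath})$ is the conjugate of $(q_i,s_i)$ and the following conditions hold.
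\begin{enumerate}
\item In $\Pic(C)\otimes\Q$, all linear relations among $h$ and the $33+16|I|$ points listed in $B_0$, $q_i$, $S_i$ are generated by the relations
$$\sum_{x\in S_i}x=6e_i,\qquad\text{where } e_i=2h-\sum_{x\in q_i}x .$$
\item None of these points reduces to $c_1$ or $c_2$.
\item Each $g_i:=g(q_i,s_i)$ is a local isomorphism at $P_1$ and $P_2$ and fixes them.
\end{enumerate}
We denote by $A_i\in{\rm GL}(T_1)\times{\rm GL}(T_2)$ the pair of differentials of $g_i$.
\end{definition}

Condition (1) implies the hypotheses of Lemma \ref{lem:block} and the disjointness of all the sets $B_0,q_i,S_i,S_i'$. Indeed, any failure gives a non-trivial relation involving at most two points of each $S_i$. As $x'=e_i-x$ for $x\in S_i$, condition (1) remains true when some of the $S_i$ are replaced by $S_i'$.

Set $S_i^+:=S_i$ and $S_i^-:=S_i'$. For each vertex $\varepsilon$ of the cube $\{+,-\}^I$, let $Y^\varepsilon$ be the blow-up of $\P^2$ at
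$$B_0\cup\bigcup_{i\in I}\big(q_i\cup S_i^{\varepsilon_i}\big).$$
Since $g_i$ fixes the points of $C$, the map $g_i^{\varepsilon_i}$ is an isomorphism from $Y^\varepsilon$ to the surface at the adjacent vertex in direction $i$. Thus every edge path in the cube defines an isomorphism. Let $Y$ be the real surface at the vertex $(+,\ldots,+)$, and set
$$G:=\{\gamma\in\Aut(Y)\mid \gamma \text{ is the identity on } C\}.$$

\begin{proposition}\label{prop:cube}
Every element of $G$ is given by a unique reduced loop at $(+,\ldots,+)$. In particular, $G$ is a finitely generated free group, and its elements are defined over $K$ and fix $P_1,P_2$. An element of $G$ is real if and only if its reduced loop uses only directions $i$ with $\bar\imath=i$.
\end{proposition}

\begin{proof}
On $Y^\varepsilon$, let $v_i$ be the class attached to $g_i^{\varepsilon_i}$ in Lemma \ref{lem:block}. Then
$$v_i\cdot H=12,\qquad v_i^2=-12,\qquad v_i\cdot v_l=144\quad(i\ne l).$$
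Let $\gamma:Y^\varepsilon\to Y^{\varepsilon'}$ be an isomorphism equal to the identity on $C$. Put $D:=\gamma^*H$ and $\deg\gamma:=D\cdot H$. Lemma \ref{lem:block} gives
\begin{equation}\label{eq:deg}
\deg(\gamma\circ g_i^{-\varepsilon_i})=\deg\gamma+2D\cdot v_i .
\end{equation}
Since $D|_C=h$, condition (1) yields $D=H+\sum m_iv_i$ with $m_i\in\Q$. For $x\in S_i^{\varepsilon_i}$ we have $m_i=D\cdot E_x\ge0$, as $D$ is nef. Moreover,
$$0=D^2-H^2=\sum_i m_i\,(D\cdot v_i+12).$$
If all $m_i$ vanish, then $\gamma$ is a projective transformation fixing $C$ pointwise. So it is the identity and $\varepsilon=\varepsilon'$. Otherwise $D\cdot v_i<0$ for some $i$, and \eqref{eq:deg} lowers the degree. By induction, $\gamma$ is given by a path.

For $i\ne l$, the class $v_i+v_l$ has positive square and positive degree, so $D\cdot(v_i+v_l)>0$ by the Hodge index theorem. Hence, if one direction lowers the degree in \eqref{eq:deg}, all the others raise it. It follows that the degree increases strictly when a reduced path is built up edge by edge. So a non-empty reduced loop never gives the identity, which proves the uniqueness.

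Conjugation replaces each direction $i$ in a reduced loop by $\bar\imath$. The last assertion thus follows from the uniqueness.
\end{proof}

The differentials at $P_1$ and $P_2$ define a representation
$$\rho:G\to{\rm GL}(T_1)\times{\rm GL}(T_2).$$
Its value on a loop is the corresponding product of the $A_i^{\pm1}$.

\begin{definition}\label{def:core}
Let $k_0\subset\C$ be a countable algebraically closed field such that $P_1$, $P_2$ and all centres of $Y$ are defined over the field $\Omega_0$ of Puiseux series with coefficients in $k_0$. Choose $c\in C(\R)\setminus C(k_0)$. For $d=(d_1,d_2)\in\sD_1\times\sD_2$ defined over $\Omega_0$, let $Z(d)$ be obtained from $Y$ by blowing up $P_1,P_2$ and then the points $d_1,d_2$ of the exceptional curves. Let $X(d)$ be the blow-up of $Z(d)$ at $c$.
\end{definition}

Here is the main result of this section.

\begin{theorem}\label{thm:isom}
The isomorphisms $X(d)\to X(d')$ over $\Omega$ are exactly the lifts of the elements $\gamma\in G$ such that $\rho(\gamma)d=d'$.
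\end{theorem}

\begin{proof}
Such an element fixes $P_1$, $P_2$ and $c$, so it lifts. Conversely, by Proposition \ref{prop:marker} below, every isomorphism $X(d)\to X(d')$ descends to an isomorphism $\psi:Z(d)\to Z(d')$ which is the identity on $C$. The linear system $|K_{Z(d)}+C|$ has the single member
$$E_{P_1}+E_{d_1}+E_{P_2}+E_{d_2},$$
whose support is the exceptional locus of $Z(d)\to Y$. The same holds for $d'$. So $\psi$ descends to some $\gamma\in G$. By Proposition \ref{prop:cube}, $\gamma$ fixes each $P_j$. Since it lifts to $\psi$, it sends $d_j$ to $d'_j$.
\end{proof}

\section{Rigidity of surfaces which degenerate onto a cubic}\label{sect3}

Let $X$ be an iterated blow-up of $\P^2$ over $\Omega$. Its centres are defined over the fraction field of $R=\C[[\pi]]$, where $\pi$ is a suitable root of $t$. Blowing up their closures one after another, we get a smooth projective model $\sX$ over $R$.

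\begin{definition}
We say that $X$ {\it degenerates onto $C$} if, for some admissible order of the blow-ups, each centre reduces to a point of the strict transform of $C$ in the special fibre, and if $33$ of the centres are points of $\P^2$ with distinct reductions.
\end{definition}

The special fibre of $\sX$ then contains an anticanonical curve $C_0$ identified with $C$. A line bundle $M$ on $X$ extends uniquely to $\sX$. Restriction to $C_0$ gives a line bundle $\red(M)$ on the complex curve $C$, of degree $-K_X\cdot M$.

\begin{proposition}\label{prop:period}
Let $X$ and $X'$ degenerate onto $C$, and let $\varphi:X\to X'$ be any isomorphism. Then there is an automorphism $\iota$ of the complex curve $C$ such that
$$\red(\varphi^*M)=\iota^*\red(M)\qquad\text{for all } M\in\Pic(X').$$
\end{proposition}

\begin{proof}
The morphism $f:X\to X'\to\P^2$ is given by a complete linear system, and it contracts four divisors to centres of $X'$ in general position. So, for a suitable $\pi$, both surfaces and $\varphi$ are defined over $\C((\pi))$. We will use the following fact.

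\smallskip\noindent
$(*)$ {\it The closure in $\sX$ of a curve with rational components does not contain $C_0$.}
\smallskip

\noindent
Indeed, after a finite base change, the closure of a component is dominated by a blow-up of $\P^1_R$, and the special fibre of such a blow-up has only rational components.

\medskip\noindent
{\it Step 1: a second model of the plane.}
Let $\Lambda$ be the module of sections of the extension of $f^*\sO(1)$ to $\sX$. It is an $R$-lattice in the space of linear forms over $\C((\pi))$, and it defines a model $\P(\Lambda)$ of $\P^2$. An element of $\Lambda\setminus\pi\Lambda$ does not vanish on the special fibre of $\sX$. By $(*)$, it does not vanish on $C_0$. As $\red(f^*\sO(1))$ has degree $3$, we get
$$\Lambda/\pi\Lambda\simeq H^0\big(C_0,\red(f^*\sO(1))\big).$$
This gives an embedding $\iota$ of $C_0$ as a smooth cubic $C_1$ in the special fibre of $\P(\Lambda)$.

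Let $p\in\P^2$ be a centre of $X'$. By $(*)$, the closure of $\varphi^*E_p$ cuts out on $C_0$ an effective divisor of degree $1$, that is, a point $r_p$. Let $J$ be a set of such centres and $\mathcal Z_J$ its closure in $\P(\Lambda)$. A form which vanishes on $\mathcal Z_J$ pulls back to a section vanishing along $\sum_{p\in J}\varphi^*E_p$. So its restriction to $C_0$ vanishes on $\sum_{p\in J}r_p$. Comparing lengths, we obtain
\begin{equation}\label{eq:limit}
\text{the special fibre of $\mathcal Z_J$ is the divisor $\textstyle\sum_{p\in J}\iota(r_p)$ of $C_1$.}
\end{equation}

\medskip\noindent
{\it Step 2: this model is the standard one.}
By the theory of elementary divisors, the standard lattice of linear forms has a basis $\ell_0,\ell_1,\ell_2$ such that $\Lambda$ is a scalar multiple of $\langle\ell_0,\pi^a\ell_1,\pi^b\ell_2\rangle$ with $0\le a\le b$. Suppose that $b>0$. Set
$$x:=\ell_1/\ell_0,\qquad y:=\ell_2/\ell_0,\qquad u:=\pi^ax,\qquad v:=\pi^by .$$

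In the standard model, $33$ centres of $X'$ reduce to distinct points of $C$. A line contains at most three of these points. So ten of them satisfy $\ell_0\ne0$ and have distinct values of $x$. Four of the ten lie on a curve $y=P(x)$ with $\deg P\le3$. This rational curve meets $C$ in at most nine points, so it misses a fifth one. Let $J$ be the set of the five corresponding centres.

Regard $x,y,u,v$ as functions on $J$, that is, as elements of $R^5$. By our choice, $R[x]=R^5$ and $y=\sum_{n=0}^4\alpha_nx^n$ with $\alpha_n\in R$ and $\alpha_4$ a unit. Hence
\begin{equation}\label{eq:interp}
v=\sum_{n=0}^4\pi^{b-na}\alpha_nu^n .
\end{equation}
The coordinate ring of $\mathcal Z_J$ is $A:=R[u,v]\subset R^5$. We claim that $A=R[u]$. This is clear if $a=0$. If $a>0$, then by \eqref{eq:limit} the ring $A/\pi A$ is a quotient of a local ring of a smooth curve. By Nakayama's lemma, $A=R[u]$ or $A=R[v]$. The Vandermonde determinant shows that $R[u]$ has colength $10a$ in $R^5$, while $R[v]$ has colength at least $10b\ge 10a$. So $A=R[u]$ in both cases.

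Therefore the coefficients in \eqref{eq:interp} belong to $R$, and $b\ge4a$. As $b>0$, the coefficients with $n\le3$ are divisible by $\pi$. Thus $v$ is a multiple of $u^4$ in $A/\pi A$ if $a>0$, and it is zero there if $a=0$. In both cases the line $v=0$ meets the special fibre of $\mathcal Z_J$ in a scheme of length at least $4$. This contradicts \eqref{eq:limit} and B\'ezout's theorem. Hence $a=b=0$.

\medskip\noindent
{\it Step 3: conclusion.}
Now \eqref{eq:limit} says that $\iota(r_p)$ is the reduction of $p$. So $C_1$ and $C$ have $33$ common points and are equal. We have $\red(\varphi^*H)=\iota^*h$ by the definition of $\iota$. If $p'$ is a centre of $X'$ equal or infinitely near to $p\in\P^2$, then $E_{p'}\le E_p$ and $-K_{X'}\cdot E_{p'}=1$. By $(*)$, it follows that $\red(\varphi^*E_{p'})=r_p$, and likewise $\red(E_{p'})=\iota(r_p)$. These classes and $H$ generate $\Pic(X')$.
\end{proof}

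\begin{proposition}\label{prop:marker}
Every isomorphism $\varphi:X(d)\to X(d')$ descends to an isomorphism $\psi:Z(d)\to Z(d')$ which is the identity on $C$.
\end{proposition}

\begin{proof}
The surface $X:=X(d)$ degenerates onto $C$. Indeed, blow up first the centres lying on $C$. Their closures stay on the strict transform of $C\times{\rm Spec}\,R$, and none of them reduces to $c_1$ or $c_2$. Then $P_j$ reduces to $c_j$, and $d_j$ to the tangent direction of $C$ there. The set $B_0$ supplies the $33$ points. The same holds for $X(d')$.

All centres other than $c$ reduce to points of $C(k_0)$, whereas $c\notin C(k_0)$. So for $M\in K_X^\perp$, the point $\red(M)$ of $\Pic^0(C)$ is defined over $k_0$ if and only if $M\cdot E_c=0$. The automorphism $\iota$ in Proposition \ref{prop:period} acts on $\Pic^0(C)$ by $\pm1$. Hence $\varphi^*$ respects the sublattices orthogonal to both the canonical class and $E_c$. Writing $Z:=Z(d)$, we deduce that
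$$\varphi^*E_c=\alpha E_c+\beta K_Z .$$
Here $\alpha,\beta$ are integers, since $K_Z$ is primitive in $\Pic(Z)$. Taking squares, we get $-1=-\alpha^2+\beta^2K_Z^2$. As $K_Z^2\le-2$, we have $\beta=0$, and $\alpha=1$ by effectivity. So $\varphi$ preserves $E_c$ and descends to an isomorphism $\psi$ with $\psi(c)=c$.

Both $Z(d)$ and $Z(d')$ are defined over $\Omega_0$, and so is the linear system $|\psi^*H|$. The morphism to $\P^2$ given by an $\Omega_0$-basis of this system differs from $Z(d)\to Z(d')\to\P^2$ by a projective transformation. The latter sends four $\Omega_0$-points in general position to points of $B_0$. Therefore $\psi$ is defined over $\Omega_0$. Since $\Omega_0$ is algebraically closed and $c\notin C(\Omega_0)$, the point $c$ is a generic point of $C$ over $\Omega_0$. So $\psi(c)=c$ implies that $\psi$ is the identity on $C$.
\end{proof}

\section{Existence of special systems}\label{sect4}

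Suppose that real bases of $T_1,T_2$ and an integer $\nu\ge1$ are given. A {\it small shear} is a matrix in ${\rm SL}_2(\C[[t]])$ which is congruent to $1$ modulo $t^\nu$ and fixes a vector $(\zeta,1)$ with $\zeta\in\C[[t]]$. We call $(\zeta:1)$ its direction; for the identity matrix we take $\zeta=0$. This section is devoted to the following result.

\begin{theorem}\label{thm:exist}
The bases and $\nu$ can be chosen so that small shears preserve $\sD_1$ and $\sD_2$, and the following holds. Let $I$ be a finite set with an involution, and let $A_i$, $i\in I$, be pairs of small shears with $A_{\bar\imath}=\overline{A_i}$. Then there is a special system with differentials $A_i$.
\end{theorem}

The pencil $q_i$ will control the directions of the two shears, and the section $s_i$ their sizes. For $P\in\P^2$ and general $q\in C^4$, let $\delta_P(q)$ be the tangent direction at $P$ of the conic through $q$ and $P$. Set
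$$\delta:=(\delta_{P_1},\delta_{P_2}):C^4\dashrightarrow\P(T_1)\times\P(T_2).$$

\begin{lemma}\label{lem:delta}
There is a dense Zariski open set $U\subset C^4$ on which $\delta$ is a smooth morphism, such that no non-zero invariant $1$-form of $C^4$ vanishes identically on a component of a fibre of $\delta|_U$.
\end{lemma}

\begin{proof}
A pencil of conics is determined by its field of tangent directions. So, as $P$ varies, the differentials of the functions $\delta_P$ span the cotangent space of $C^4$ at a general point. Two of them are therefore independent on the tangent space to the fibre of the sum map $C^4\to\Pic^4(C)$. The existence of a point $q$ where this happens is an open condition on the pair of points of $\P^2$, defined over $\Q$. Hence it holds for $(P_1,P_2)$. Thus $\delta$ is dominant, and the general plane $\ker d\delta$ is not tangent to a fibre of the sum map.

Let $\mathcal A\subset C^4$ be the smallest abelian subvariety whose Lie algebra contains the planes $\ker d\delta$ at all points where $\delta$ is smooth. It has dimension at least $2$ and is invariant under permutations of the factors. As $C$ has no complex multiplication, $\mathcal A$ corresponds to a subrepresentation of $\Q^4$. We have just excluded the kernel of the sum, so $\mathcal A=C^4$.

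There are only countably many abelian subvarieties. So for very general $q$, the component of the fibre through $q$ lies in no translate of a proper one. The invariant $1$-forms then restrict injectively to this component. This injectivity is detected by a jet of finite order along the fibre at $q$. Hence it holds for all $q$ in a dense open set.
\end{proof}

Fix a non-zero regular $1$-form $\omega$ on $C$ defined over $\Q$, and a point $o\in C(\R)\setminus\{c_1,c_2\}$. Shrink $U$ so that it is real and so that, for $q\in U$, the conics of the pencil through $P_1,P_2,o$ are smooth, distinct and give fibres transverse to $C$. Normalize the function $z$ by
$$z(P_1)=0,\qquad z(P_2)=1,\qquad z(o)=\infty .$$
The function $\eta:=dz/\omega$ on $C$ is anti-invariant under the involution $x\mapsto x'$, and
$$H^0(C,6e)=\big\{a(z)+b(z)\eta\ \big|\ \deg a\le6,\ \deg b\le4\big\}.$$
In the notation of Lemma \ref{lem:block}, multiplication by $\eta$ on $V$ induces a vector field $\xi$ tangent to the conics. On the conic through $P_j$, it vanishes only at the two points of $C$. So
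$$n_j(q):=\xi(P_j)\otimes dz\in{\rm End}(T_j)$$
is a non-zero nilpotent endomorphism with kernel $\delta_{P_j}(q)$. It is a real rational function of $q$, and we may assume that it is regular on $U$.

\begin{lemma}\label{lem:W}
Let $q\in U$ and $\lambda_1,\lambda_2\in K$. Let $W\subset H^0(C,6e)$ be defined by
$$b(0)=b(1)=0,\qquad b'(0)=\lambda_1a(0),\qquad b'(1)=\lambda_2a(1).$$
\begin{enumerate}
\item If $s\in W$ and $a(0)a(1)\ne0$, then $g(q,s)$ is a local isomorphism at $P_j$, fixes $P_j$, and has differential $1+\lambda_jn_j(q)$ there.
\item Let $\chi\in\Z^{12}$ have entries which are not all equal, and let $m\in\Pic(C)$. Then a general $s\in W$ has twelve distinct zeros, and no ordering $x_1,\ldots,x_{12}$ of them satisfies $\sum\chi_nx_n=m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $g(q,s)$ is induced by $1+(b/a)\eta$. The function $b/a$ vanishes at $z(P_j)$ with derivative $\lambda_j$. The assertion follows.

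(2) The space $W$ contains $z^2(z-1)^2H^0(C,2e)$, and $2e$ is very ample. It also contains a section with $a=1$ and $\deg b\le3$, which does not vanish over $z=0$ or $z=1$. So $W$ has no base point and maps $C$ birationally onto its image. The monodromy group of the general hyperplane section of an irreducible non-degenerate curve in characteristic zero is the full symmetric group \cite[Chapter III, \S1]{ACGH85}. So the ordered zeros of general sections fill an irreducible subvariety of $C^{12}$ of positive dimension, invariant under permutations. The vectors $\chi$ such that $\sum\chi_nx_n$ is constant on it span a proper subrepresentation of $\Q^{12}$ containing $(1,\ldots,1)$. This can only be the line through $(1,\ldots,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
We use the $t$-adic topology, for which $K_\R$ and $K$ are complete. Since $C(\R)^4$ is Zariski dense, we can choose $q^0\in U\cap C(\R)^4$ such that $c_1,c_2,o$ are not in $q^0$ and lie on distinct conics of its pencil. Let $\sU\subset U(K)$ be a small ball around $q^0$, on which $q\equiv q^0$ modulo $t$ and the norms of the $n_j(q)$ are constant. For $q\in\sU$, the functions $z$ and $\eta$ are regular on $C\times{\rm Spec}\,\C[[t]]$ at the closed points $c_1,c_2$.

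By the implicit function theorem, $\delta$ has an analytic section defined over $K_\R$, with values in $\sU$, on a product of two discs around $\delta(q^0)$. Choose the real bases so that both discs become $\{(\zeta:1)\mid\zeta\in\C[[t]]\}$. Take $\nu$ so large that small shears preserve the $\sD_j$, and that for $q\in\sU$ every small shear with direction $\delta_{P_j}(q)$ has the form $1+\lambda\, n_j(q)$ with $\lambda\in t\C[[t]]$.

Choose $B_0\subset C(\R)\setminus\{c_1,c_2\}$ so that $h$ and its $33$ points are independent. We now treat the orbits $\{i,\bar\imath\}$ one at a time. At each stage, $\Gamma$ denotes the countable group of classes in $\Pic(C)$ having a non-zero multiple in the group generated by $h$ and the points already chosen.

\medskip\noindent
{\it Choice of $q_i$.}
Let $\mathcal M\subset\sU$ be the fibre of $\delta$ over the pair of directions of $A_i$. It is a non-empty analytic manifold, and it has real points if $\bar\imath=i$.

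Assume that $\bar\imath=i$. By Lemma \ref{lem:delta}, for $\chi\in\Z^4\setminus\{0\}$ the map $q=(x_1,\ldots,x_4)\mapsto\chi(q):=\sum\chi_nx_n$ is non-constant on every non-empty open set of real points of $\mathcal M$. By Baire's theorem, there is a real $q_i\in\mathcal M$ whose four points are independent modulo $\Gamma$.

If $\bar\imath\ne i$, apply the same argument on the whole of $\mathcal M$ to the maps $q\mapsto\chi(q)+\chi'(\bar q)$ with $(\chi,\chi')\ne0$. They are nowhere locally constant, since the differential of the first term is $K$-linear and that of the second is antilinear. We get $q_i$ such that the eight points of $q_i$ and $q_{\bar\imath}:=\overline{q_i}$ are independent modulo $\Gamma$. In both cases, we enlarge $\Gamma$ by the new points.

\medskip\noindent
{\it Choice of $s_i$.}
Write $A_i=(1+\lambda_jn_j(q_i))_{j=1,2}$ and let $W$ be as in Lemma \ref{lem:W}. It is real if $\bar\imath=i$. Since $\lambda_j\in t\C[[t]]$, the open subset of $W$ where $a\equiv1$ and $b\equiv0$ modulo $t$ is non-empty, and it has real points if $\bar\imath=i$. A section in this subset is a unit at $c_1$ and $c_2$, so none of its zeros reduces to these points.

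If $\bar\imath=i$, then Lemma \ref{lem:W}(2) and Baire's theorem give a real $s_i$ in this subset whose zeros satisfy, modulo $\Gamma$, only the relation on their sum. If $\bar\imath\ne i$, each unwanted relation among the zeros of two sections defines a subset of $W\times\overline W$ which is not Zariski dense. The pairs $(s,\bar s)$ are the points of a $K_\R$-form of this vector space. So Baire's theorem again gives $s_i$ such that $s_i$ and $s_{\bar\imath}:=\overline{s_i}$ satisfy no unwanted relation.

Conditions (1) and (2) of Definition \ref{def:special} hold by construction. Condition (3) and the values of the differentials follow from Lemma \ref{lem:W}(1).
\end{proof}

\section{Real forms and the word problem}\label{sect4b}

We begin with a variant of Mihailova's construction. It has to be adapted, because only pairs of shears are available as generators and only loops of the cube give automorphisms.

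Every finitely presented group embeds in a finitely presented acyclic group \cite{BDM83}. So we may assume that $Q\subset\widetilde Q=F/N$, where $F$ is free on $x_1,\ldots,x_m$ with $m\ge2$, the subgroup $N$ is the normal closure of a finite set $\mathcal R$, and $H_1(\widetilde Q,\Z)=H_2(\widetilde Q,\Z)=0$. Let $M\subset F\times F$ be generated by the finite set
$$\Sigma:=\big\{(x_n,x_n)^{\pm1},\ (rx_nr^{-1},x_n)^{\pm1}\ \big|\ 1\le n\le m,\ r\in\mathcal R\big\}.$$

\begin{lemma}\label{lem:group}
There are elements $y_1,\ldots,y_l\in[F,F]$ representing the generators of $Q$, and a finitely generated subgroup $M_0\subset[M,M]$, with the following property. For a word $w$ in the generators of $Q$, set $\tilde w:=w(y_1,\ldots,y_l)$. Then
$$w=1\text{ in }Q\iff(\tilde w,1)\in M_0\iff(\tilde w,1)\in M .$$
\end{lemma}

\begin{proof}
Set $N_1:=[F,N]$ and $N_2:=[F,N_1]$. The group $M$ contains the diagonal of $F$ and the elements $([r,x_n],1)$, hence $N_1\times1$. So $[M,M]$ contains $N_2\times1$ and the diagonal of $[F,F]$.

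Every central extension of $\widetilde Q$ splits, by the universal coefficient theorem. Applying this twice, we get a homomorphic section $\widetilde Q\to F/N_2$. Its image is perfect, so it lies in the image of $[F,F]$. Let $y_1,\ldots,y_l\in[F,F]$ lift the images of the generators of $Q$. Then $\tilde r\in N_2$ for each defining relator $r$ of $Q$. Let $M_0$ be generated by the pairs $(y_n,y_n)$ and $(\tilde r,1)$.

If $w=1$ in $Q$, then $w$ is a product of conjugates of relators and their inverses, so $(\tilde w,1)\in M_0$. If $(\tilde w,1)\in M$, then $\tilde w\in N$, since the two entries of an element of $M$ agree modulo $N$. So $w=1$ in $Q$.
\end{proof}

Fix the bases and $\nu$ of Theorem \ref{thm:exist}. For $\zeta\in\C$, consider the small shear
$$U_\zeta:=1+t^\nu\begin{pmatrix}\zeta\\1\end{pmatrix}\begin{pmatrix}1&-\zeta\end{pmatrix}.$$
A product $U_{\zeta_1}^{a_1}\cdots U_{\zeta_p}^{a_p}$ with $p\ge1$, $a_n\ne0$ and $\zeta_n\ne\zeta_{n+1}$ is a polynomial in $t$ whose leading coefficient has rank one. So the $U_\zeta$ freely generate a subgroup of ${\rm PGL}_2(K)$. Their conjugates in this group are small shears.

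Identify $x_n$ with $U_n$. Let $f\mapsto f^\pm$ be the isomorphisms from $F$ onto the groups $F^\pm$ given by $x_n^\pm:=U_{n\pm\sqrt{-1}}$. The three groups generate the free product
$$\mathbb F:=F*F^+*F^- .$$
Conjugation fixes the elements of $F$ and exchanges $f^+$ and $f^-$.

Observe how a given element can be made the value of a loop. Suppose that it is a word in pairs of small shears in which each letter has exponent sum zero. Match each occurrence of a letter with an occurrence of its inverse. For each matched pair, introduce a new index $i$, and let $A_i$ be the right-hand member of the pair. Read from right to left, the word is then a loop of the cube which uses each new direction twice.

By this observation and Theorem \ref{thm:exist}, there is a special system whose indices are of the following three kinds.

\medskip\noindent
{\bf (S1)} Indices with $\bar\imath=i$ and $A_i\in\Sigma$. Each generator of $M_0$ is the value of a loop in these directions.

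\medskip\noindent
{\bf (S2)} Pairs $i\ne\bar\imath$ with $A_i=A_{\bar\imath}=(x_n,1)^{\pm1}$ for some $n$. The elements $(y_1,1),\ldots,(y_l,1)$ and $([x_1,x_2],1)$ are values of loops in these directions.

\medskip\noindent
{\bf (S3)} Pairs $i\ne\bar\imath$ with $A_i=\sigma^+$ and $A_{\bar\imath}=\sigma^-$ for some $\sigma\in\Sigma$. Each generator of $M_0^+$ is the value of a loop in these directions.

\medskip

As $\mathbb F$ is countable, we can choose real directions $d_j\in\sD_j$ with trivial stabilizer in $\mathbb F$. Choose $k_0$ in Definition \ref{def:core} so that their orbits are defined over $\Omega_0$, and then choose $c$. For $f\in\mathbb F$, set $X[f]:=X(fd_1,d_2)$. The conjugate of $X[f]$ is $X[\bar f]$. Since $\rho(G)\subset\mathbb F\times\mathbb F$, Theorem \ref{thm:isom} gives
\begin{equation}\label{eq:final}
{\rm Isom}\big(X[f_1],X[f_2]\big)=\big\{\gamma\in G\ \big|\ \rho(\gamma)=(f_2f_1^{-1},1)\big\}.
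\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set
$$X:=X[1],\qquad X_w:=X[\tilde w],\qquad V_w:=X[\tilde w^+].$$
We first prove (1)--(3) with $K_\R$ and $\Omega$ in place of $\R$ and $\C$.

(1) By \eqref{eq:final}, $\Aut(X)=\ker\rho$. This group is countable, hence discrete. It has infinite index in $G$ by (S2). It is non-trivial, as it contains the loop around a square with directions $i,\bar\imath$ from (S2). A non-trivial normal subgroup of infinite index in a free group is free of infinite rank.

(2) The surface $X_w$ is real. By (S2) we have $(\tilde w,1)\in\rho(G)$, so $X_w\simeq X$. By Proposition \ref{prop:cube}, the real elements of $G$ are the loops in the directions (S1). Their images under $\rho$ form a group lying between $M_0$ and $M$. By \eqref{eq:final} and Lemma \ref{lem:group}, a real isomorphism $X_u\to X_w$ exists if and only if $wu^{-1}=1$ in $Q$.

(3) If $w=1$ in $Q$, then $(\tilde w^+,1)\in M_0^+\subset\rho(G)$ by (S3), so $V_w\simeq X$. Conversely, assume that $V_w$ is isomorphic to its conjugate $X[\tilde w^-]$. Then $(\tilde w^+(\tilde w^-)^{-1},1)\in\rho(G)$. Consider the homomorphism $\mathbb F\to F$ which is trivial on $F$ and $F^-$ and sends $f^+$ to $f$. It maps every $A_i$ into $M$. Hence $(\tilde w,1)\in M$, and $w=1$ in $Q$.

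It remains to pass to $\R$ and $\C$. Let $k\subset K_\R$ be a finitely generated field over which $Y\to\P^2$, the points $P_j$, $d_j$, $c$, the bases of the $T_j$ and $t$ are defined, and such that all $g_i$ are defined over $k':=k(\sqrt{-1})$. Then $X_w$ is defined over $k$ and $V_w$ over $k'$.

The field $k$ embeds in $\R$. Indeed, write it as a simple algebraic extension of a purely transcendental field $\Q(t_1,\ldots,t_p)$. As $k$ is formally real, Tarski's transfer principle shows that the minimal polynomial has a simple real root on a non-empty open subset of $\R^p$. It suffices to pick a point there with algebraically independent coordinates.

The isomorphism schemes in \eqref{eq:final} are locally of finite type over $k'$, and all their $\Omega$-points are $k'$-rational. So they have the same points over $\C$. Such a point is fixed by complex conjugation, in $\Omega$ or in $\C$, exactly when it is defined over $k$. Hence (1)--(3) hold over $\R$ and $\C$.

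Finally, $X[f]$ is the blow-up of a fixed surface at the point $fd_1$ of a fixed rational curve. This point is obtained by multiplying matrices over $k'$. So equations for $X_w$ and $V_w$ can be computed from $w$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By a theorem of Miller \cite{Mil71}, see also \cite{NS18}, there is a finitely presented group $Q$ in which equality of words is a universal computably enumerable equivalence relation. Apply Theorem \ref{thm:main} to this group. Part (2) gives the first assertion for $d=2$. Since $Q$ is infinite, $V_w$ has infinitely many real forms if $w=1$ and none otherwise. This gives the second assertion for $d=2$.

For $d>2$, take products with $\P^{d-2}$. Our surfaces have discrete automorphism groups, so the fibres of the projection to the surface are the orbits of the identity component of the automorphism group. An isomorphism between two such products, over $\R$ or over $\C$, therefore induces an isomorphism of the surfaces over the same field. Both assertions follow.
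\end{proof}

\end{document}
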